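# On the 2D hyperbolic sine-Gordon model beyond $\beta^2=4\pi$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the damped sine-Gordon equation on the two-dimensional torus, with space-time white noise and free-field data. We prove that its renormalised approximations converge almost surely, locally in time, whenever $\beta^2<5\pi$. Earlier results stop near $2.046\pi$. The new range passes $4\pi$, where individual terms of the perturbative expansion begin to diverge. The proof expands the solution to a high order in the high-frequency part of the noise.

## 1. Introduction and main results

We consider the following stochastic wave model on $\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$:
$$
\begin{cases}\partial_t^2u+\partial_tu+(1-\Delta)u+\gamma\sin(\beta u)=\sqrt2\,\xi,\\ (u,\partial_tu)|_{t=0}=(u_0+\phi_0,\;u_1+\phi_1).\end{cases}\tag{1.1}
$$
Here $\xi$ is a space-time white noise, $u_0$ is the Gaussian free field with covariance $(1-\Delta)^{-1}$, and $u_1$ is a spatial white noise. The three are independent. The pair $(\phi_0,\phi_1)\in H^2\times H^1$ is real and deterministic, and $\beta,\gamma\in\mathbb R$. The solution is not expected to be a function, so the sine must be renormalised.

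**Definition 1.1.** Let $\Psi$ be the stationary Gaussian field that solves (1.1) when $\gamma$, $\phi_0$ and $\phi_1$ vanish. For dyadic $N$, let $\Pi_N$ be the projection onto the frequencies $|n|\le N$. For $q=\pm1$, set
$$
\Psi_N=\Pi_N\Psi,\qquad \gamma_N=e^{\frac{\beta^2}2\mathbb E[\Psi_N^2]},\qquad \Theta^q_N=\gamma_Ne^{\imath q\beta\Psi_N}.
$$
We denote by $u_N$ the global solution of (1.1) with $\gamma$ replaced by $\gamma\gamma_N$ and $(\xi,u_0,u_1)$ replaced by $(\Pi_N\xi,\Pi_Nu_0,\Pi_Nu_1)$.

Oh, Robert, Sosoe and Wang [10] constructed the dynamics for $\beta^2<2\pi$. Their paper [9] allows every $\beta$ for the undamped equation with deterministic data, where the variance of the linear solution is small for short times. That smallness is absent here. The largest range we know of for free-field data is due to Zine [12]:
$$
\beta^2<2\pi\Big(1+\frac{3\sqrt{241}-41}{122}\Big)\approx2.046\pi .
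$$
Zine also identified $6\pi$ as the critical value, which leaves the intermediate range open. We shall treat
$$
0<\beta^2<5\pi.\tag{1.2}
$$

This range contains a change of regime. At $\beta^2=4\pi$, the expansion of the solution acquires divergent terms and the Gibbs measure becomes singular with respect to the free field [7]. For the parabolic equation, this value was passed by Hairer and Shen [8], and the whole subcritical range was reached in [3]. Both papers use regularity structures, which are not available for the wave operator.

### 1.1. Heuristic considerations

Set $a=\beta^2/4\pi$, so that $\gamma_N$ is of order $N^a$. Let $\phi$ be the linear evolution of $(\phi_0,\phi_1)$, and let $\mathcal I$ be the Duhamel operator, with kernel $\mathcal G$. The difference $v_N=u_N-\Psi_N$ solves
$$
v=\phi+\mathcal I\Big(\sum_{q=\pm1}c_q\Theta_N^qe^{\imath q\beta v}\Big),\qquad c_q=\frac{\imath\gamma q}2 .\tag{1.3}
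$$
The limit of $\Theta_N^q$ has regularity just below $-a$, and $\mathcal I$ gains one derivative. A direct fixed-point argument therefore needs $1-a>a$, that is $\beta^2<2\pi$.

Deya [5] met a similar obstruction for a quadratic wave equation with fractional noise. His remedy was to expand the solution further, construct the new terms by moment computations, and solve for the remainder deterministically. We follow this idea to a high order. Two difficulties appear.

The first is a divergence. The term $\Theta^+\mathcal I\Theta^-$, called a dipole, has expectation of order
$$\int \mathcal G(y)|y|^{-2a}dy,$$
which is infinite for $a\ge1$. As in [8], the two possible signs of a dipole cancel to leading order. What remains is a difference falling on $\mathcal G$ or on the covariance of $\Psi$. Both are singular along light cones, and the difference gains only half a derivative. This suffices when $2a-2<\frac12$, which is (1.2).

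The second difficulty is the remainder, for which the weak smoothing of $\mathcal I$ does not close a fixed-point argument at low regularity. We instead use an induction on the cut-off, and expand around the solution already built from the frequencies below some $M$. Each occurrence of a frequency $L>M$ gains $L^{-\varepsilon}$, but also loses a fixed power of $M$. The loss wins when $L$ is close to $M$.

To overcome this, we give each frequency band a complex amplitude and choose $M$ separately for each Taylor coefficient. Either some band occurs rarely in the coefficient, and we put $M$ just below that band, or the lower bands occur so often that Cauchy's inequality makes the coefficient negligible.

### 1.2. Stochastic constructions

Fix $\theta$ such that
$$\max(\tfrac13,\,2a-2)<\theta<\tfrac12 .$$
For $z=(t,x)\in\mathbb R^{1+2}$, set
$$
d(z)=\big|t-|x|\big|,\qquad g_\alpha(z)=|z|^{-1/2}d(z)^{-\alpha},\qquad G=\mathbf 1_{t>|x|}\,g_{1/2},\qquad \widetilde G=\mathbf 1_{t>|x|}\,g_{1/2+\theta}.
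$$
We work on $Q_T=[0,T]\times\mathbb T^2$ with $T\le\frac14$. Light cones then do not wrap around the torus and have diameter less than one. We write $\|\cdot\|$ for the norm of $C(Q_T;\mathbb C)$ and for the associated operator norm.

**Definition 1.2.** For $\Lambda\ge1$, a *$\Lambda$-background* consists of deterministic functions $b_{\pm1}$ and $(f_k)_{k\ge2}$, and of an integral operator $\mathsf R$, such that $\|b_q\|_{C^\theta}\le\Lambda$, $\|f_k\|\le|\beta|^k\Lambda$, and
$$
\begin{aligned}
|\mathsf R(z,y)|&\le\Lambda G(z-y),\\
|\mathsf R(z,y)-\mathsf R(z',y)|&\le\Lambda|z-z'|^\theta\big(\widetilde G(z-y)+\widetilde G(z'-y)\big).
\end{aligned}\tag{1.4}
$$

Take a dyadic $M$ and finitely many dyadic pairs $M\le L_j\le L_j'$. The field $\vartheta_L^q=\Theta_L^q/\Theta_M^q$ is independent of $\Psi_M$. Consider the equation
$$
w=\mathsf R\Big[\sum_{k\ge2}\frac{f_k}{k!}w^k+\sum_j\lambda_j\sum_qc_qb_q\big(\vartheta^q_{L_j'}-\vartheta^q_{L_j}\big)e^{\imath q\beta w}\Big].\tag{1.5}
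$$
It has a unique formal solution $w=\sum_{\mathbf n\ne0}w_{\mathbf n}\lambda^{\mathbf n}$. The coefficients $w_{\mathbf n}$ are our stochastic objects.

**Proposition 1.3.** *Assume (1.2). There is $\varepsilon\in(0,1)$, depending only on $\beta$ and $\theta$, such that for every $\Lambda$-background, every $\mathbf n\neq0$ and every $p<\infty$,*
$$
\sup_{z\in Q_T}\|w_{\mathbf n}(z)\|_{L^p(\Omega)}\le C\Lambda^{4|\mathbf n|}\prod_jL_j^{-\varepsilon n_j}.
$$
*The constant $C$ depends only on $\beta,\gamma,\theta,p$ and $|\mathbf n|$.*

### 1.3. Main results

**Theorem 1.4.** *Let $0<\beta^2<5\pi$. There are $\delta,C>0$ with the following property. For every $T\in(0,\frac14]$, on an event of probability at least $1-CT^\delta$, there is $v\in C^\delta(Q_T)$ such that*
$$
\|u_N-\Psi_N-v\|_{C^\delta(Q_T)}\le C_TN^{-\delta}\qquad\text{for all dyadic }N .
$$
*In particular, almost surely there is $T_0>0$ such that $u_N$ converges to $u=\Psi+v$ in $C([0,T_0];H^{-\alpha})$ for every $\alpha>0$. The term $\gamma\gamma_N\sin(\beta u_N)$ converges in distributions, and $u$ solves (1.1) with this limit in place of the sine term.*

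**Remark 1.5.** The theorem does not reach $6\pi$. The restriction comes from the condition $2a-2<\theta<\frac12$ in Proposition 1.3. The result is also local in time: in their smaller ranges, [10, 12] prove global existence and invariance of the Gibbs measure, which we do not address. Those papers regularise the nonlinearity, whereas we regularise the noise and the data.

**Remark 1.6.** Several ingredients come from earlier work.

- Induction on the cut-off, with conditioning on the low frequencies, is used by Bringmann [2] and by Deng, Nahmod and Yue [4].
- Cluster estimates for the Coulomb gas and the dipole cancellation go back to [1, 8].
- Physical-space estimates on light cones, and an $L^\infty$ framework, appear in [12, 6].
- Newton's method on shrinking complex domains is classical in KAM theory.

The new ingredients are the choice of $M$ in Lemma 2.4 and the estimate to all orders in Proposition 1.3.

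Section 2 solves the equation from its Taylor coefficients and deduces Theorem 1.4. Section 3 proves Proposition 1.3. Constants implicit in $\lesssim$ never depend on $T$ or on the cut-offs.

## 2. Auxiliary (deterministic) equation

### 2.1. Basic preliminary results

The kernel of $\mathcal I$ is
$$
\mathcal G(t,x)=\mathbf 1_{t>|x|}\,\frac{e^{-t/2}\cos\big(\frac{\sqrt3}2\sqrt{t^2-|x|^2}\big)}{2\pi\sqrt{t^2-|x|^2}} .
$$
On bounded sets,
$$
|\mathcal G|\lesssim G,\qquad|\mathcal G(z)-\mathcal G(z')|\lesssim|z-z'|^\theta\big(\widetilde G(z)+\widetilde G(z')\big).\tag{2.1}
$$
For the second bound, use the mean value theorem if one of the points lies inside the cone, at distance more than $2|z-z'|$ from its boundary. Otherwise bound the two terms separately.

We shall use the algebra $\mathcal E$ with norm
$$\|f\|_{\mathcal E}=\|f\|+\sup_t\|\nabla_{t,x}f(t)\|_{L^2}.$$
Note that $\phi\in\mathcal E\cap C^\theta$. For $k\in\mathbb Z^3$, set $e_k(z)=e^{\imath k\cdot z}$.

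**Lemma 2.1.**

(i) *One has $\|\mathcal If\|\le T^2\|f\|$ and $\|\mathcal If\|_{C^\theta}+\|\mathcal If\|_{\mathcal E}\lesssim\|f\|$.*

(ii) *If $g\in\mathcal E$, then $\mathcal Ig=\sum_k\hat g_ke_k$ on $Q_T$ for some coefficients with $\sum_k\langle k\rangle^4|\hat g_k|^2\lesssim\|g\|_{\mathcal E}^2$.*

(iii) *If $V$ is bounded, then $1-\mathcal IV$ has an inverse $R$. The operator $\mathsf R=R\mathcal I$ satisfies (1.4) with $\Lambda\lesssim(1+\|V\|)^2(1+\|R\|)$.*

*Proof.* Item (i) follows from the formula for $\mathcal G$, from (2.1), and from the energy estimate.

For (ii), continue $g$ by $g(T)$ up to time one. The energy estimate and the equation put $\mathcal Ig$ in $H^2([0,1]\times\mathbb T^2)$. Extend it to an element of $H^2(\mathbb T^3)$.

For (iii), the Neumann series converges because $\mathcal I$ is a Volterra operator. Lorentz invariance and homogeneity give, for kernels supported in the forward cone,
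$$(t^2-|x|^2)^{-1/2-\theta}*(t^2-|x|^2)^{-1/2}=c\,(t^2-|x|^2)^{1/2-\theta}.$$
Hence $G*G$ and $\widetilde G*G$ are locally bounded. Now
$$
\mathsf R(\cdot,y)-\mathcal G(\cdot-y)=R\,\mathcal I\big(V\mathcal G(\cdot-y)\big)=\mathcal I\big(V\mathsf R(\cdot,y)\big).
$$
The middle expression is $O(\|R\|\|V\|)$ and is supported in the forward cone of $y$, where $G,\widetilde G\gtrsim1$. This gives the first bound in (1.4). The last expression and (2.1) give the second. ∎

Set $\kappa=\|\phi\|_{L^\infty(Q_{1/4})}+2$. We say that $F(z,v)=\sum_qc_q\Xi^q(z)e^{\imath q\beta v}$ has *size $P$* if
$$\|\Xi^q\|\le P^{3/2}\qquad\text{and}\qquad\|\nabla_{t,x}\Xi^q\|\le P^4.$$
We always take $P$ large. Then $F$ and its first two $v$-derivatives are bounded by $P^2$ for $|v|\le\kappa+1$.

By Gronwall's lemma, the equation $v=\phi+\mathcal IF(v)$ has at most one continuous solution. By Lemma 2.1(iii) and the implicit function theorem, the solution persists under small changes of $\phi$ and $F$, and depends holomorphically on them. We also need a quantitative version.

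**Lemma 2.2.** *Let $F$ have size $P$. Suppose that $\|\tilde v\|\le\kappa$ and*
$$
\|(1-\mathcal IF'(\tilde v))^{-1}\|\le P^k,\qquad r:=\|\tilde v-\phi-\mathcal IF(\tilde v)\|\le P^{-2k-3}.
$$
*Then there is a solution $v$ with $\|v-\tilde v\|\le2P^kr$ and $\|(1-\mathcal IF'(v))^{-1}\|\le2P^k$. The same holds with $\phi$ replaced by any continuous function.*

*Proof.* The map
$$v\mapsto v-(1-\mathcal IF'(\tilde v))^{-1}\big(v-\phi-\mathcal IF(v)\big)$$
has Lipschitz constant at most $2P^{2k+2}r\le\frac12$ on the ball of radius $2P^kr$ about $\tilde v$. It therefore has a fixed point there. The bound on the inverse follows by a Neumann series. ∎

### 2.2. Solving the equation from its expansion

With $\varepsilon$ from Proposition 1.3, set
$$A=\lceil400/\varepsilon\rceil,\qquad n_*=\lceil700A/\varepsilon\rceil .$$

**Proposition 2.3.** *Let $M$ be large and $P=M^A$. Let $F_\zeta=F_0+\zeta F_1$ have size $P$ for all complex $|\zeta|\le M^{\varepsilon/8}$. Suppose that $X_0=\phi+\mathcal IF_0(X_0)$, with*
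$$\|X_0\|\le\kappa-3M^{-\varepsilon/8},\qquad\|(1-\mathcal IF_0'(X_0))^{-1}\|\le P.$$
*Let $\sum_n\zeta^nX_n(\psi)$ be the solution of $v=\phi+\psi+\mathcal IF_\zeta(v)$ for small $(\zeta,\psi)$. Let $Y_n$ be the differential of $X_n$ at $\psi=0$. Assume that*
$$
\|X_n(0)\|+P^{-1}\Big(\sum_k\langle k\rangle^{-4}\|Y_ne_k\|^2\Big)^{1/2}\le M^{-\varepsilon n/4},\qquad1\le n\le n_*.\tag{2.2}
$$
*Then for $|\zeta|\le M^{\varepsilon/16}$, the equation $v=\phi+\mathcal IF_\zeta(v)$ has a solution, and*
$$
\|v-X_0\|\le3M^{-\varepsilon/8},\qquad\|(1-\mathcal IF_\zeta'(v))^{-1}\|\le P^{10}.
$$

*Proof.* Set
$$\tilde v=\sum_{n\le n_*}\zeta^nX_n(0),\qquad\tilde Y=\sum_{n\le n_*}\zeta^nY_n,\qquad V=F_\zeta'(\tilde v).$$
For $|\zeta|\le M^{\varepsilon/8}$, assumption (2.2) and Lemma 2.1(ii) give
$$\|\tilde v-X_0\|\le2M^{-\varepsilon/8},\qquad\|\tilde Y\mathcal Ig\|\lesssim P\|g\|_{\mathcal E}.$$

Consider the two residuals
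$$\tilde v-\phi-\mathcal IF_\zeta(\tilde v)\qquad\text{and}\qquad(1-\mathcal IV)\tilde Y\mathcal Ig-\mathcal Ig.$$
They are holomorphic in $\zeta$ and vanish to order $n_*+1$ at zero. On the disc above they are $O(P^2)$ and $O(P^3\|g\|_{\mathcal E})$ respectively. By the Schwarz lemma and the choice of $n_*$, they are at most $P^{-40}$ and $P^{-40}\|g\|_{\mathcal E}$ when $|\zeta|\le M^{\varepsilon/16}$. Fix such a $\zeta$.

The function $\tilde v-\phi$ is the image under $\mathcal I$ of the Taylor polynomial of degree $n_*$ of $\zeta\mapsto F_\zeta(\tilde v)$. This polynomial is $O(P^2)$ by Cauchy's inequality. Hence $\|\tilde v\|_{\mathcal E}\lesssim P^2$ and $\|V\|_{\mathcal E}\lesssim P^4$.

Given a continuous $f$, put $g=V\mathcal I(Vf)$, so that $\|g\|_{\mathcal E}\lesssim P^6\|f\|$. Define
$$\mathsf Sf=f+\mathcal I(Vf)+\tilde Y\mathcal Ig.$$
Then $\|\mathsf S\|\lesssim P^7$ and $\|(1-\mathcal IV)\mathsf S-1\|\lesssim P^{-34}$. It follows that $\|(1-\mathcal IV)^{-1}\|\le P^8$. Apply Lemma 2.2 with $k=8$. ∎

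### 2.3. Proof of the main result

Choose an integer $B\ge2$ so large that, with $\eta=\varepsilon/(16B)$,
$$
(1+\varepsilon/400)^{B-1}\ge1+200/\eta .\tag{2.3}
$$
Set $M_j=2^{A^j}$. For $j>B$ and $\lambda\in\mathbb C^j$, define
$$
F_{j,\lambda}(v)=\sum_qc_q\Big[\Theta^q_{M_0}+\sum_{k=1}^j\lambda_k\big(\Theta^q_{M_k}-\Theta^q_{M_{k-1}}\big)\Big]e^{\imath q\beta v}.\tag{2.4}
$$
Let $\mathcal D_j$ be the set of $\lambda$ such that $\lambda_k=1$ for $k\le j-B$, and
$$
|\lambda_k|\le\rho_{k,j}:=M_{k-1}^{\eta(B-j+k)}\qquad\text{for }j-B<k\le j .
$$
The radii lie between $1$ and $M_{k-1}^{\varepsilon/16}$, and they decrease with $j$. The point $\lambda=(1,\dots,1)$ gives (1.3) with $N=M_j$.

Let $\Omega_j'$ be the event that $|\nabla_{t,x}\Psi_N|\le M_j^2$ on $Q_{1/4}$ for all $N\le M_j$. Kolmogorov's criterion gives $\mathbb E\sup|\nabla_{t,x}\Psi_N|\lesssim N^{3/2}$. Thus $\Omega_j'$ fails with probability $O(M_j^{-1/2})$. On $\Omega_j'$, for large $j$, the function $F_{j,\lambda}$ has size $M_j$ whenever $|\lambda_k|\le M_{k-1}^{1/8}$ for all $k$.

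Fix a large $j_0$ and take $T=M_{j_0+B}^{-2}$. Let $\Omega_j\subset\Omega_j'$ be the event on which, for every $\lambda\in\mathcal D_j$, the equation $v=\phi+\mathcal IF_{j,\lambda}(v)$ has a solution on $Q_T$ with
$$
\|v\|\le\kappa-1/j,\qquad\|(1-\mathcal IF_{j,\lambda}'(v))^{-1}\|\le M_j^{10}.\tag{2.5}
$$
This event depends only on $\Psi_{M_j}$. By Lemma 2.1(i) and the choice of $T$, we have $\Omega_j=\Omega_j'$ for $j_0\le j\le j_0+B$.

Now let $J>j_0+B$, and set
$$M=M_{J-1},\qquad P=M_J,\qquad \Omega^*=\bigcap_{J-B\le i<J}\Omega_i.$$
Fix a dyadic $N\in(M,P]$, and replace $\Theta_{M_J}^q$ by $\Theta_N^q$ in $F_{J,\lambda}$. Write $\lambda=(\lambda',\lambda_J)$. On $\Omega^*$, let $X_n(\lambda',\psi)$ be the coefficient of $\lambda_J^n$ in the solution of $v=\phi+\psi+\mathcal IF_{J,\lambda}(v)$.

**Lemma 2.4.** *For $1\le n\le n_*$ and every deterministic $\psi$ with $\|\psi\|_{C^\theta}\le1/P$,*
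$$
\Big\|\mathbf 1_{\Omega^*}\sup_{(\lambda',0)\in\mathcal D_J}\|X_n(\lambda',\psi)\|\Big\|_{L^2(\Omega)}\lesssim M^{-\varepsilon n/3}.
$$

*Proof.* Keep $\lambda_k=1$ for $k\le J-B$. Let $X_{\mathbf n}$, with $\mathbf n=(n_{J-B+1},\dots,n_J)$ and $n_J=n$, be the Taylor coefficients of the solution at the origin in the other variables. For $p\ge2$ and $J-B\le i<J$, set
$$
t_{\mathbf n}=\|\mathbf 1_{\Omega^*}X_{\mathbf n}\|_{L^p(\Omega\times Q_T)}\prod_{J-B<k<J}\rho_{k,J}^{n_k},\qquad S_i=\sum_{k>i}n_k\log M_{k-1}.
$$

*Step 1: one bound for each $i$.* Take $|\lambda_k|\le\rho_{k,J-1}$ for $J-B<k\le i$. Then $(\lambda_1,\dots,\lambda_i)\in\mathcal D_i$. On $\Omega_i$, Lemma 2.2 gives a solution $\bar v$ of $\bar v=\phi+\psi+\mathcal IF_{i,\lambda}(\bar v)$, at which the inverse in (2.5) has norm at most $2M_i^{10}$.

The difference $w=v-\bar v$ solves (1.5), with $M_i$ in the role of $M$, and with
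$$
b_q=\Theta^q_{M_i}e^{\imath q\beta\bar v},\qquad f_k=F_{i,\lambda}^{(k)}(\bar v),\qquad\mathsf R=(1-\mathcal IF_{i,\lambda}'(\bar v))^{-1}\mathcal I .
$$
By Lemma 2.1, this is an $M_i^{20}$-background once $\Psi_{M_i}$ is fixed.

Apply Proposition 1.3, conditionally on $\Psi_{M_i}$, to the coefficient of index $(n_{i+1},\dots,n_J)$. Then apply Cauchy's formula in $\lambda_{J-B+1},\dots,\lambda_i$, together with Minkowski's inequality. We have $\rho_{k,J}/\rho_{k,J-1}=M_{k-1}^{-\eta}$ and $\rho_{k,J}\le M_{k-1}^{\varepsilon/16}$. Therefore
$$
t_{\mathbf n}\le C\exp\Big(80(n_{i+1}+\dots+n_J)\log M_i-\tfrac{15}{16}\varepsilon S_i-\eta(S_{J-B}-S_i)\Big).\tag{2.6}
$$
The constant depends on $\mathbf n$ only through $n_{i+1}+\dots+n_J$.

*Step 2: choice of $i$.* Write $S=S_{J-B}$ and $s=S_{J-1}=n\log M$.

Suppose first that $S\ge(1+200/\eta)s$. Taking $i=J-1$ in (2.6) gives
$$t_{\mathbf n}\lesssim e^{-20s}e^{-\eta(S-s)/2},$$
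with a constant that depends on $\mathbf n$ only through $n$. Summing the geometric series, these terms contribute $O(e^{-20s})$.

Suppose now that $S<(1+200/\eta)s$. Then $|\mathbf n|$ is bounded independently of $J$, and so is the number of such $\mathbf n$. By (2.3), there is an index $i\in[J-B,J-2]$ with
$$S_i\le(1+\varepsilon/400)S_{i+1}.$$
For this $i$,
$$
80(n_{i+1}+\dots+n_J)\log M_i\le80(S_i-S_{i+1})+\frac{80}AS_{i+1}\le\frac{2\varepsilon}5S_i .
$$
Hence $t_{\mathbf n}\lesssim e^{-\varepsilon s/2}$.

Together, the two cases give $\sum_{\mathbf n}t_{\mathbf n}\lesssim M^{-\varepsilon n/2}$. This bounds the $L^p(\Omega)$ norm of $\mathbf 1_{\Omega^*}\sup_{\lambda'}\|X_n\|_{L^p(Q_T)}$.

*Step 3: the uniform norm.* Iterate (1.5) with $i=J-1$, using $|\vartheta_L^q|\le P^2$. This gives the crude bound $\|X_n\|_{C^\theta}\lesssim P^{8n}$ on $\Omega^*$. For $h\le T$ we have
$$\|f\|\lesssim h^{-3/p}\|f\|_{L^p}+h^\theta\|f\|_{C^\theta}.$$
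Take $h=P^{-27n}$ and $p\ge486A/\varepsilon$. ∎

*Proof of Theorem 1.4.* Apply Cauchy's formula on the circle
$$\psi=\mu e_k/(P\|e_k\|_{C^\theta}),\qquad|\mu|=1.$$
It shows that $Y_ne_k$ satisfies the bound of Lemma 2.4, multiplied by $P\langle k\rangle^\theta$. The series $\sum_{k\in\mathbb Z^3}\langle k\rangle^{2\theta-4}$ converges, since $\theta<\frac12$. By Chebyshev's inequality, (2.2) holds for all $\lambda'$ and all dyadic $N\in(M,P]$, outside a subset of $\Omega^*$ of probability $O(M^{-\varepsilon/6}\log P)$.

On the rest of $\Omega^*\cap\Omega_J'$, Proposition 2.3 applies with $\zeta=\lambda_J$. For $N=P$ it shows that $\Omega_J$ holds, because $3M^{-\varepsilon/8}\le\frac1{J-1}-\frac1J$. For $\lambda=(1,\dots,1)$ it gives
$$
\|v_N-v_{M_{J-1}}\|\le3M_{J-1}^{-\varepsilon/8}\le3N^{-\varepsilon/(8A)},\qquad M_{J-1}<N\le M_J.
$$
By induction, this holds for every $J>j_0+B$, outside an event of probability $O(M_{j_0}^{-\varepsilon/7})$.

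Since $v_N$ is real, (1.3) also gives $\|v_N\|_{C^\theta}\lesssim N^2$. Interpolation yields convergence in $C^\delta$ at the rate $N^{-\delta}$, for some $\delta>0$.

For a general small $T$, take the largest $j_0$ with $T\le M_{j_0+B}^{-2}$. Then $M_{j_0}$ is at least a fixed power of $1/T$, which gives the stated probability. For the other values of $T$, enlarge $C$.

Finally, $\Psi_N\to\Psi$ almost surely in $C([0,1];H^{-\alpha})$. The convergence of the sine term is then read off from the equation. ∎

## 3. Stochastic constructions

For dyadic $K\ge2$, let $\Gamma_K$ be the covariance function of $\Psi_K-\Psi_{K/2}$. Set $\nu=2\theta-\frac12$. Then $0<\nu\le\theta$ and $\frac12-\nu\le\theta$. The next two lemmas are proved in Section 3.2.

**Lemma 3.1.** *One has $\Gamma_K(0)=\frac{\log2}{2\pi}+O(K^{-1})$. For $z=(t,x)$ with $|z|\le1$, and for $j\le2$,*
$$
|\nabla^j\Gamma_K(z)|\lesssim K^j(1+K|z|)^{-1/2}\big(1+K\big||t|-|x|\big|\big)^{-1/2}.
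$$

**Lemma 3.2.** *Let $\mathcal B$ be a ball of radius $\sigma$, and let $0<D\le1$. Assume that $\mathcal B$ and all the points below lie in a fixed bounded set.*

(i) *One has $\int_{\mathcal B}G\lesssim\sigma^2$ and $D^\theta\int_{\mathcal B\cap\{|z|\ge D\}}\widetilde G\lesssim\sigma^2$.*

(ii) *If the centre $y$ of $\mathcal B$ satisfies $|y|\ge2\sigma$, then $\int_{\mathcal B}G\lesssim\sigma^{5/2}|y|^{-1/2}$ and $\int_{\mathcal B}\widetilde G\lesssim\sigma^{2+\theta}g_\nu(y)$.*

(iii) *One has $\int_{\mathcal B}G(y_1-z)g_\nu(y_2-z)\,dz\lesssim\sigma$.*

(iv) *One has $D^\theta\int_{\mathcal B\cap\{|z-y_2|\ge D\}}\widetilde G(y_1-z)g_\nu(y_2-z)\,dz\lesssim\sigma|y_1-y_2|^{-\theta}$.*

We also use the following consequence of Cauchy's inequality.

(★) *Let $0<\delta_j\le1$, and let $\Phi$ be an entire function bounded by $\Phi_*$ on $\prod_j\{|s_j|\le2/\delta_j\}$. Take the difference of $\Phi$ in every variable, between two points of the closed unit disc. The result is $O(\Phi_*\prod_j\delta_j)$.*

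### 3.1. Proof of Proposition 1.3

We may assume that $p$ is even. Fix $z_0\in Q_T$. In this proof, $u$ and $v$ denote vertices, and constants may depend on $p$ and $|\mathbf n|$.

*Step 0: expansion in forests.* The coefficient $w_{\mathbf n}(z_0)$ is a sum over labelled rooted trees, with two kinds of vertices.

- There are $|\mathbf n|$ *charged* vertices. Each carries a charge $q_v=\pm1$ and a pair of cut-offs $(L_v,L_v')$. The pair $(L_j,L_j')$ is used $n_j$ times.
- The other vertices are *neutral*, with $q_v=0$. Each has at least two children, so there are fewer than $|\mathbf n|$ of them.

The root is joined to an additional neutral vertex $0$, placed at $z_0$. If there are $m'$ neutral vertices besides $0$, the combinatorial weight is $1/(\mathbf n!\,m'!)$. It does not depend on the shape of the tree.

The conjugate of $w$ solves an equation of the same form as (1.5). Thus $\mathbb E|w_{\mathbf n}(z_0)|^p$ is a finite combination of expressions
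$$
I=\int\sum_{\text{forests}}\ \sum_{\text{charges}}\mathsf A\ \mathbb E\prod_{v\text{ charged}}\big(\vartheta^{q_v}_{L_v'}-\vartheta^{q_v}_{L_v}\big)(z_v)\ \prod_{v\ne0}dz_v .\tag{3.1}
$$
Here the vertex set is fixed and is divided into $p$ groups. A forest consists of one tree on each group. The amplitude $\mathsf A$ is the product of:

- a factor $\mathsf R(z_u,z_v)$ for each $v\ne0$, where $u$ is the parent of $v$;
- a factor $c_{q_v}b_{q_v}(z_v)(\imath q_v\beta)^k$ for each charged vertex $v$ with $k$ children;
- a factor $f_k(z_v)$ for each neutral vertex $v\neq0$ with $k$ children.

Half of the groups use the conjugate background. All points lie in the backward cone of $z_0$.

There are at most $2p|\mathbf n|$ vertices besides $0$, and each will cost at most $\Lambda^2$. This accounts for the power of $\Lambda$ in the statement, and we omit it from now on.

*Step 1: sectors and the Coulomb factor.* Expand the product in (3.1) by choosing $\ell_v\in\{L_v,L_v'\}$ for each charged vertex. The expectation of the corresponding term is, up to its sign,
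$$
W=\exp\Big(-\beta^2\sum_{u<v}q_uq_v\sum_{M<K\le\min(\ell_u,\ell_v)}\Gamma_K(z_u-z_v)\Big).\tag{3.2}
$$

For a dyadic *level* $\tau\le1$, link any two points at distance at most $\tau$. Call the connected components the $\tau$-*clusters*. A *sector* is a set of configurations that have the same clusters at every level. Let $I_{\mathcal S}$ be the part of $I$ coming from a sector $\mathcal S$.

Let $\tau_{uv}$ be the smallest level at which $u$ and $v$ are in the same cluster. Then $\tau_{uv}/2<|z_u-z_v|\lesssim\tau_{uv}$. Set $\tau_v=\min_{u\ne v}\tau_{uv}$.

By Lemma 3.1,
$$
\sum_K\Big|\Gamma_K(z_u-z_v)-\frac{\log2}{2\pi}\mathbf 1_{K\tau_{uv}\le1}\Big|\lesssim1 .
$$
Inserting this in (3.2) gives
$$
W\lesssim\prod_{\tau<1/M}\ \prod_{\tau\text{-clusters }\mathcal C}2^{a\,[\sum q_v^2-(\sum q_v)^2]}.\tag{3.3}
$$
The sums run over the charged $v\in\mathcal C$ with $\ell_v\ge1/\tau$. The bracket is at most $2\lfloor|\mathcal C|/2\rfloor$. When $|\mathcal C|=2$, it is positive only if both vertices enter the sums, with opposite charges.

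We shall prove two bounds, for some $\varepsilon_0\in(0,1)$ depending only on $\beta$ and $\theta$:
$$
|I_{\mathcal S}|\lesssim\prod_{v\text{ charged}}L_v^{-1/4}\tau_v^{-2},\tag{3.4}
$$
$$
|I_{\mathcal S}|\lesssim\prod_v\tau_v^{\varepsilon_0}.\tag{3.5}
$$
Their geometric mean, with weight $\varepsilon_0/8$ on (3.4), is at most
$$\prod_{v\text{ charged}}L_v^{-\varepsilon_0/32}\ \prod_v\tau_v^{\varepsilon_0/2}.$$
The number of sectors with $\min_v\tau_v=2^{-k}$ grows only polynomially in $k$. So these bounds are summable, and the proposition follows with $\varepsilon=\varepsilon_0/32$.

*Step 2: proof of (3.4).* For each charged $v$ with $L_v\tau_v\ge1$, replace $\mathbf 1_{K\le\ell_v}$ in (3.2) by
$$\mathbf 1_{K\le L_v}+s_v\mathbf 1_{L_v<K\le L_v'},$$
and set $\delta_v=(L_v\tau_v)^{-1/4}$. Keep the other cut-offs fixed.

The exponent in (3.2) becomes a polynomial of degree two in $s$. By Lemma 3.1, the coefficient of $s_v$ is $O(\delta_v^2)$. The coefficient of $s_us_v$ is $O(\min(\delta_u^2,\delta_v^2))$, hence $O(\delta_u\delta_v)$.

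Apply (★) between $0$ and $1$, and use the bound $W\lesssim\prod\tau_v^{-a}$ from (3.3). The expectation in (3.1) is then at most a constant times
$$\prod_{v\text{ charged}}\tau_v^{-a}(L_v\tau_v)^{-1/4}.$$
The edge kernels are integrable, and $a+\frac14\le2$. This proves (3.4).

*Step 3: cancellations.* We turn to (3.5), for which we fix the cut-offs $\ell_v$. Set $\bar a=\max(a,1)$, so that $2\bar a<2+\theta$.

A *twin* is a two-point set that is a cluster exactly at the levels $r\le\tau<D$, where $D\ge100r$. Its two points are within $r$ of each other, and farther than $D/2$ from every other point.

A twin with opposite nonzero charges is called a *dipole* if its points are joined by an edge, and a *pair* otherwise. The *leader* of a dipole is the parent, and the leader of a pair is the vertex with the smaller label. The other vertex is the *follower*. Each remaining vertex is *single* and is its own leader. Singles, pairs and dipoles are called *units*.

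Split the sum in (3.1) according to the list of units, their leaders, and which dipoles have a child outside themselves. Split the sector according to the order of the leaders' times. Write $i\prec j$ if the leader of unit $i$ has a larger time than the leader of unit $j$.

An edge between two units points into the past. Its length in time is comparable to its Euclidean length, and therefore exceeds the sum of the diameters of the two units. Consequently the unit of the parent always precedes the unit of the child.

**(a) Dipoles with a child.** Let the dipole be at $z,z'$. Among its outside children, *mark* the one with the smallest label, and call it $u$. Attaching $u$ to either end gives two forests of the same class. Their amplitudes differ only in the factors $\imath q\beta\mathsf R(z,z_u)$ and $-\imath q\beta\mathsf R(z',z_u)$. By (1.4), the sum of these factors is at most a constant times
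$$
(r/D)^\theta\cdot D^\theta\big(\widetilde G(z-z_u)+\widetilde G(z'-z_u)\big).\tag{3.6}
$$
Different dipoles mark different edges, so these summations can be done simultaneously. We bound every unmarked edge by $G$.

**(b) Childless dipoles.** For such a dipole, with ends $u$ and $v$, set
$$r^*=\max(r,1/\ell_u,1/\ell_v).$$
Its own levels $r\le\tau<D$ contribute at most $\max(1,D/r^*)^{2a}$ to (3.3). If $r^*>D/100$, this is bounded and no cancellation is needed.

Let $\mathcal L$ be the set of the remaining childless dipoles. Give the ends of $j\in\mathcal L$ the charges $(s_j,-s_j)$, with $s_j=\pm1$. The amplitude depends on $s_j$ only through
$$
s_j\,b_{s_j}(z)b_{-s_j}(z')=s_j(\alpha_j+s_j\alpha_j'),\qquad|\alpha_j|\lesssim1,\quad|\alpha_j'|\lesssim r_j^\theta .
$$
The Coulomb factor has the form
$$W=W_0\exp\Big(\sum_j\mu_js_j+\sum_{i\prec j}\mu_{ij}s_is_j\Big),$$
where $W_0$ does not depend on these signs.

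Each coefficient $\mu$ is a difference between the two ends of a dipole. If $Kr_j^*\le1$, both ends of $j$ enter (3.2) at frequency $K$, and the mean value theorem gains a factor $Kr_j^*$. Lemma 3.1 therefore gives
$$
|\mu_j|+|\mu_{ij}|\lesssim\sum_K\min(1,Kr_j^*)(KD_j)^{-1/2}\lesssim(r_j^*/D_j)^{1/2}.\tag{3.7}
$$
Likewise $|\mu_{ij}|\lesssim(r_i^*/D_i)^{1/2}$. Using the differences at both dipoles, and $0<\nu<\frac12$, we also get
$$
|\mu_{ij}|\lesssim\sum_y\sum_K(K^2r_i^*r_j^*)^\theta(K|y|)^{-1/2}(1+Kd(y))^{-1/2}\lesssim(r_i^*r_j^*)^\theta\sum_yg_\nu(y).\tag{3.8}
$$
Here $y$ runs over the four vectors from an end of $j$ to an end of $i$. Since $i\prec j$, their time components are at least $-|y|/25$. This is why the cone distance of Lemma 3.1 can be replaced by $d(y)$.

Set
$$
E_j=1+\sum_{i\in\mathcal L,\ i\prec j}(D_iD_j)^\theta\sum_yg_\nu(y),\qquad\delta_j=\min\big(1,(r_j^*/D_j)^\theta E_j\big).
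$$
Then $|\mu_j|+|\alpha_j'|\lesssim\delta_j$. We also have $|\mu_{ij}|\lesssim\delta_i\delta_j$. This follows from (3.8) if $\delta_j<1$, and from $|\mu_{ij}|\lesssim(r_i^*/D_i)^{1/2}$ if $\delta_j=1$.

Because of the factors $s_j$ in the amplitude, the sum over the signs is a difference in every $s_j$. By (★), it is $O(W_0\prod_j\delta_j)$. By (3.7), $W_0$ is comparable to $W$, so it obeys (3.3).

**The resulting bound.** Set $E_j=1$ for dipoles outside $\mathcal L$. Since $r^*\ge r$, the integrand is bounded by a finite sum of terms
$$
\prod_{\tau<1}\prod_{|\mathcal C|\ge3}2^{2\bar a\lfloor|\mathcal C|/2\rfloor}\ \prod_{\text{pairs}}\Big(\frac Dr\Big)^{2\bar a}\ \prod_{\text{dipoles}}\Big(\frac Dr\Big)^{2\bar a-\theta}E_j\ \prod_{v\ne0}k_v .\tag{3.9}
$$
For an unmarked edge, $k_v$ is the kernel $G$. For the edge marked by a dipole $i$, it is $D_i^\theta\widetilde G$, based at one end of $i$. Two-point clusters that are not twins last for a bounded number of levels, and have been absorbed in the constant.

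*Step 4: integration.* List the vertices according to $\prec$, with each follower immediately after its leader. The vertex $0$ comes first. For $v\ne0$, set
$$\sigma_v=\min\{\tau_{uv}:u\text{ precedes }v\}.$$
Then $z_v$ lies in a ball of radius $O(\sigma_v)$ about a specified earlier point. In a pair or a dipole, the follower has $\sigma_v=r$ and the leader has $\sigma_v\ge D$.

We integrate the units from last to first. The factors $k_v$ and $E_j$ of a unit involve only that unit and earlier ones. Below, $\sigma$ is the value of $\sigma_v$ for the leader.

We shall need the following estimate. Let $k_v$ be the edge kernel of a leader $v$, and let $y_2$ be an end of an earlier dipole $i$. Assume that $k_v$ is not the edge marked by $i$. Then
$$
\int k_v\,(DD_i)^\theta g_\nu(y_2-z_v)\,dz_v\lesssim D^\theta\sigma\le\sigma^{1+\theta}.\tag{3.10}
$$
If $k_v$ is unmarked, this is Lemma 3.2(iii). Otherwise $k_v$ is based at an end $y_1$ of a dipole $i'\ne i$, and we use Lemma 3.2(iv). The isolation of the dipoles gives $|z_v-y_2|>D_i/2$ and $|y_1-y_2|>D_{i'}/2$, as required.

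There are four kinds of units.

- **A single vertex** contributes $\sigma^2$, by Lemma 3.2(i).

- **A dipole outside $\mathcal L$** contributes $\sigma^2r^2$, by the same estimate.

- **A pair** contributes $\sigma^{1+\theta}r^2(r/D)^\theta$. To see this, integrate the follower first, using Lemma 3.2(ii). An unmarked edge gives $r^2(r/D)^{1/2}$, and the leader then gives $\sigma^2$. An edge marked by a dipole $i$ gives
$$r^2(r/D)^\theta\,(DD_i)^\theta g_\nu(y_2-z_v),$$
where $v$ is the leader. A dipole marks only one edge, so (3.10) applies.

- **A dipole in $\mathcal L$** contributes $\sigma^{1+\theta}r^2$. The dipoles occurring in $E_j$ are childless, so they mark no edge. Write the position of the follower as $z_v-y$, with $|y|\le r$. The constant term of $E_j$ is handled by Lemma 3.2(i), and the terms attached to the leader by (3.10). For the terms attached to the follower, repeat the proof of (3.10) with $y_2+y$ in place of $y_2$, and then use
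$$\int_{|y|\le r}G(y)|y_1-y_2-y|^{-\theta}dy\lesssim r^2|y_1-y_2|^{-\theta}.$$
This last bound is immediate if $|y_1-y_2|\ge2r$. Otherwise, summing Lemma 3.2(i) over dyadic balls bounds the integral by a constant times $r^{2-\theta}$.

Put $e_v=1+\theta$ for the leaders of pairs and dipoles, and $e_v=2$ for the other vertices. We have shown that
$$
|I_{\mathcal S}|\lesssim\sum\ \prod_{v\ne0}\sigma_v^{e_v}\ \prod_{\tau<1}\prod_{|\mathcal C|\ge3}2^{2\bar a\lfloor|\mathcal C|/2\rfloor}\prod_{\text{pairs, dipoles}}\Big(\frac Dr\Big)^{2\bar a-\theta},\tag{3.11}
$$
where the sum is over the finitely many classes and orders of Step 3.

*Step 5: power counting.* We have $\sigma_v\le\tau$ exactly when $v$ is not the first vertex of its $\tau$-cluster. Each term of (3.11) can therefore be written as $\prod_{\tau<1}\prod_{\mathcal C}2^{-\omega(\mathcal C)}$, with $\omega(\mathcal C)=0$ for one-point clusters.

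If $\mathcal C$ is a pair or a dipole, then $\omega(\mathcal C)=2+\theta-2\bar a>0$. For the other two-point clusters, $\omega(\mathcal C)=2$.

Suppose that $|\mathcal C|=m\ge3$. Apart from its first vertex, $\mathcal C$ contains at most $\lfloor(m-1)/2\rfloor$ leaders of pairs or dipoles. Since $2\bar a<2+\theta$,
$$
\omega(\mathcal C)\ge2(m-1)-(1-\theta)\Big\lfloor\frac{m-1}2\Big\rfloor-(2+\theta)\Big\lfloor\frac m2\Big\rfloor .
$$
The right-hand side equals $k$ for $m=2k+1$, and $k-1-\theta$ for $m=2k$. In both cases it is at least $m/8$.

Thus $\omega(\mathcal C)\ge\varepsilon_0|\mathcal C|$ for every cluster with at least two points, where
$$\varepsilon_0=\min\big(\tfrac18,\ 1+\tfrac\theta2-\bar a\big)>0.$$
A vertex $v$ belongs to such a cluster at every level $\tau\ge\tau_v$. This proves (3.5), and hence the proposition. ∎

### 3.2. Proofs of the technical lemmas

*Proof of Lemma 3.1.* With $\omega_n=(\frac34+|n|^2)^{1/2}$, we have
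$$
\Gamma_K(t,x)=\frac{e^{-|t|/2}}{4\pi^2}\sum_{K/2<|n|\le K}\frac{e^{\imath n\cdot x}}{1+|n|^2}\Big(\cos(\omega_nt)+\frac{\sin(\omega_n|t|)}{2\omega_n}\Big).
$$
This function is $C^2$, and its value at zero is as stated. The claimed bound is at least a constant times $K^{j-1}$, so errors of that size may be discarded.

Up to such errors, a derivative of order $j$ is a bounded combination of sums
$$\sum_{K/2<|n|\le K}m(n)e^{\imath(n\cdot x\pm t|n|)},$$
where $m$ is smooth and homogeneous of degree $j-2$.

In each coordinate of $n$, the derivative of the phase is monotone and bounded by $2$. Van der Corput's lemma [11, Lemma 4.8] states that $\sum e^{2\pi\imath f(n)}=\int e^{2\pi\imath f}+O(1)$ on any interval where $f'$ is monotone and $|f'|\le c<1$. Apply it in each coordinate, with partial summation. This replaces the sum by the integral, with error $O(K^{j-1})$.

In polar coordinates $n=\varrho\omega$, the angular integral equals $\sum_\pm e^{\pm\imath\varrho|x|}m_\pm(\varrho x)$, where
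$$|m_\pm(y)|+|y||\nabla m_\pm(y)|\lesssim(1+|y|)^{-1/2}.$$
Estimating the radial integral directly, or after one integration by parts, gives the bound
$$K^j(1+K|x|)^{-1/2}\big(1+K\big||t|-|x|\big|\big)^{-1}.$$
Either $|x|\gtrsim|z|$ or $\big||t|-|x|\big|\gtrsim|z|$, so the lemma follows. ∎

*Proof of Lemma 3.2.* For $\alpha<1$, the integral of $d^{-\alpha}$ over a time interval of length $2\sigma$ is $O(\sigma^{1-\alpha})$.

(i) Both integrands are at most $|x|^{\alpha-1}d^{-\alpha}$, with $\alpha=\frac12$ or $\alpha=\frac12+\theta$. Integrate in $t$ and then in $x$.

(ii) We have $\int_{\mathcal B}g_\alpha\lesssim\sigma^3|y|^{-1/2}(d(y)+\sigma)^{-\alpha}$. Both claims follow, the second because $(\frac12+\theta)-(1-\theta)=\nu$.

For the last two items, write $y_k=(t_k,x_k)$ and $d_k=d(y_k-z)$. Integrating first in time gives, for $\alpha<1$ and $k=1,2$,
$$
\int_{\mathcal B}|x-x_1|^{-1/2}|x-x_2|^{-1/2}d_k^{-\alpha}\,dz\lesssim\sigma .\tag{3.12}
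$$

(iii) Use $d_1^{-1/2}d_2^{-\nu}\le d_1^{-1/2-\nu}+d_2^{-1/2-\nu}$ and (3.12).

(iv) Set $\alpha=\frac12+\theta$ and $X=|y_1-y_2|$. Since $\nu\le\theta$, it suffices to prove the bound with $X^{-\nu}$ in place of $X^{-\theta}$.

Suppose first that $|x_1-x_2|\le X/4$. Then
$$d_1+d_2\ge|t_1-t_2|-|x_1-x_2|\ge X/2.$$
Hence $d_1^{-\alpha}d_2^{-\nu}\lesssim X^{-\nu}(d_1^{-\alpha}+d_2^{-\alpha})$, and (3.12) applies.

Suppose now that $|x_1-x_2|>X/4$. Since $|z-y_2|\ge D$ and $\frac12-\nu\le\theta$,
$$
D^\theta g_\nu(y_2-z)\lesssim\big|(t_2-t)^2-|x_2-x|^2\big|^{-\nu}.
$$
Use polar coordinates $(\varrho,\varphi)$ for $x$, centred at $x_1$. The quadratic expression becomes $c+2\varrho|x_1-x_2|\cos\varphi$, with $c$ independent of $\varphi$. Because $\nu<\frac12$, the integral in $\varphi$ is $O((\varrho X)^{-\nu})$, uniformly in $c$. What remains is
$$
X^{-\nu}\iint\varrho^{1/2-\nu}|t_1-t-\varrho|^{-\alpha}\,dt\,d\varrho ,
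$$
taken over a square of side $2\sigma$. This is $O(\sigma X^{-\nu})$. ∎
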